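\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{dirichlet}{Theorem (The Dirichlet Problem)}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Corners of Solutions to Special Lagrangian Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} For every dimension and every phase we find all possible dimensions of the subdifferential of a solution to the Special Lagrangian Equation. Each of them occurs for the Dirichlet problem on a ball with polynomial data. In $\R^3$ an explicit quartic gives a non-differentiable solution.

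\section{Introduction}

This paper concerns the Special Lagrangian Equation \cite{HL1}
\begin{equation}\label{sle}
F(D^2u):=\arctan\lambda_1+\dots+\arctan\lambda_n=\theta,\qquad |\theta|<n\pi/2,
\end{equation}
where $n\ge3$ and the $\lambda_j$ are the eigenvalues of $D^2u$. Let $B\subset\R^n$ be the unit ball. By Harvey and Lawson \cite{HL2}, the problem
\begin{equation}\label{dp}
\begin{cases}F(D^2u)=\theta&\text{in }B,\\ u=f&\text{on }\partial B\end{cases}
\end{equation}
has a unique continuous weak solution for each continuous $f$. If $|\theta|\ge(n-2)\pi/2$, then all weak solutions of \eqref{sle} are analytic \cite{WY2}.

For the remaining, subcritical, phases solutions can be singular. Nadirashvili and Vl\u adu\c t \cite{NV} found, for $n=3$ and any $|\theta|<\pi/2$, analytic data for which the solution of \eqref{dp} is $C^{1,1/3}$ and no better. They conjectured that smooth data on a ball always give $C^1$ solutions. Wang and Yuan \cite{WY1} obtained the exponents $1/5,1/7,\dots$ as well. Mooney and Savin \cite{MSa} constructed a Lipschitz solution whose gradient jumps across a piece of a surface in $\R^3$, and Mooney and Shankar \cite{MSh} extended it to all subcritical phases and all dimensions. These solutions are defined only near the singular set. On a ball, \cite{MSa} gives solutions with non-minimal gradient graph, which are conjectured there not to be $C^1$. See also \cite{BOS} for a singular $C^{1,1}$ solution in $\R^5$ and \cite{FLW} for the failure of interior gradient estimates.

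In the examples of \cite{MSa,MSh} the gradient jumps in a single direction. We ask in how many directions it can jump at once. The subdifferential of $u$ at $z_0$ is the convex set
$$\partial u(z_0)=\{p:\ u(z)\ge u(z_0)+p\cdot(z-z_0)-o(|z-z_0|)\}.$$
We say that $u$ has a {\em $k$-corner} at $z_0$ if this set has dimension $k\ge1$. Sums of the known examples in separate variables give corners with $k\le n/3$.

Our main result (Theorem \ref{main}) is the complete answer: $k$-corners exist {\em if and only if}
\begin{equation}\label{range}
(2k-n)\frac\pi2<\theta<(n-2)\frac\pi2 .
\end{equation}
Thus $k=1$ occurs at all subcritical phases, and $k$ can be as large as $n-2$. Under \eqref{range} we show that:

\smallskip
$(i)$ for some polynomial $f$ the solution of \eqref{dp} has a $k$-corner;

\smallskip
$(ii)$ if $k\ge2$, some solution of \eqref{sle} has $k$-corners along a whole compact analytic submanifold of codimension $k$ (Theorem \ref{torus});

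\smallskip
$(iii)$ if $n=3$, an explicit polynomial $f$ of degree four gives a non-differentiable solution of \eqref{dp} (Theorem \ref{quartic}).

\smallskip
So in the setting of \cite{NV} the loss of $C^{1,\delta}$ regularity for $\delta>1/3$ is replaced by the loss of differentiability, and in each dimension we get the largest corners which the equation allows. For semi-convex solutions the left inequality in \eqref{range} appears in \cite[Section 3]{MSh} and in \cite{F}. The possibility of singularities of codimension $k$ is raised in \cite[Section 3]{MSh}.

As in \cite{MSa}, the singularities come from chords of the level set $\{F=\mathrm{const}\}$ which lie below it. But we use neither the Cauchy--Kowalevskaya theorem nor the Legendre transform. We show that, on a subspace of symmetry, the equation forces the gradient to stay near the {\em vertices} of a simplex. A function with this property has a corner at its minimum. The required estimates are obtained by the two-point method of Ishii and Lions \cite{IL}. Li and Wei \cite{LW} applied that method to \eqref{sle} to get a Lipschitz bound for solutions of small oscillation in $\R^3$.

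In $(i)$ we use reflection symmetries and find a corner at one point only. We expect, but do not prove, the following.

\begin{conjecture}
For all continuous data close to those in $(i)$, the $k$-corners of the solution form a set of positive $(n-k)$-dimensional measure.
\end{conjecture}

\section{Harvey--Lawson Solutions and Corners}

The weak solutions of \cite{HL2} are the viscosity solutions \cite[Remark 4.9]{HL2}. A continuous function $u$ is a {\em subsolution} if $F(D^2\phi)\ge\theta$ wherever a smooth function $\phi$ touches $u$ locally from above. {\em Supersolutions} are defined symmetrically, and a {\em solution} is both. We need the following facts; see \cite[Sections 6 and 10]{HL2} for 1) and 2), and Perron's method \cite[Section 4]{CIL} for 3).

\begin{dirichlet}
Let $\Omega$ be a bounded open set, and let $u^-,u^+\in C(\overline\Omega)$ be a subsolution and a supersolution of \eqref{sle}.

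$1).$ If $u^-\le u^+$ on $\partial\Omega$, then $u^-\le u^+$ in $\Omega$.

$2).$ If $\Omega$ is a ball, each $f\in C(\partial\Omega)$ is the boundary value of a unique solution $u\in C(\overline\Omega)$.

$3).$ If $u^-=u^+$ on $\partial\Omega$, there is a unique solution $u\in C(\overline\Omega)$ with $u^-\le u\le u^+$.
\end{dirichlet}

We put $m=n-k$ and write $z=(x,t)\in\R^k\times\R^m$. Balls $B_R$ are centered at the origin. First we bound the dimension of a corner.

\begin{proposition}\label{nec}
If a supersolution of \eqref{sle} has a $k$-corner, then $\theta>(2k-n)\pi/2$.
\end{proposition}

\begin{proof}
After a rigid motion and the subtraction of an affine function we have $u(0)=0$ and $u\ge c|x|-o(|z|)$ with $c>0$. If $m=0$, then every paraboloid $K|x|^2$ touches $u$ from below, which contradicts $\theta<n\pi/2$.

Let $m\ge1$. Fix $0<\ve<\min(1/4,\,c/3,\,c^2/6k)$. Take $r\le1$ so small that $u\ge c|x|-\ve r$ for $|x|,|t|\le r$. On the cylinder $|x|\le 3\ve r/c$, $|t|\le r$ we have
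$$u-\frac{c^2}{6\ve r}|x|^2+\frac{2\ve}{r}|t|^2\ \ge\ \frac c2|x|+\frac{2\ve}r|t|^2-\ve r .$$
The left side is positive on the boundary and zero at the origin, so it has an interior minimum. Hence
$$\theta\ge k\arctan\frac{c^2}{3\ve r}-m\arctan\frac{4\ve}r\ge(k-m)\frac\pi2-\frac{3k\ve r}{c^2}+\arctan r>(k-m)\frac\pi2 .\qedhere$$
\end{proof}

Next we give a criterion for the presence of a corner. An {\em upper gradient} of a function (in one variable, an {\em upper slope}) is the gradient, at the point of contact, of a smooth function touching it locally from above.

\begin{lemma}\label{oned}
Let $W$ be continuous on an open interval.

$1).$ If $\tau_1<\tau_2$ and $W(\tau_2)-W(\tau_1)>\mu(\tau_2-\tau_1)$, then $W$ has an upper slope $\ge\mu$ at some point of $(\tau_1,\tau_2)$.

$2).$ Suppose that $\mu$ is nowhere an upper slope of $W$, and that $W$ has an upper slope $>\mu$ at $\tau_0$. Then $W(\tau)\ge W(\tau_0)+\mu(\tau-\tau_0)$ for all $\tau>\tau_0$.
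\end{lemma}

\begin{proof}
We may assume $\mu=0$.

1). Take $\tau_3\in(\tau_1,\tau_2)$ with $W(\tau_3)>W(\tau_1)$. Let $\chi$ be smooth and nondecreasing, vanish on $[\tau_1,\tau_3]$ and tend to $+\infty$ at $\tau_2$. Then $W-\chi$ has a maximum in $(\tau_1,\tau_2)$.

2). We have $W<W(\tau_0)$ just to the left of $\tau_0$. If this also held at a point to the right, $W$ would have a local maximum, and $0$ would be an upper slope.
\end{proof}

From now on $\Delta\subset\R^k$ is a simplex with vertices $s_0,\dots,s_k$ and with the origin in its interior. We put
$$H(x)=\max_i s_i\cdot x,\qquad d=\dist(0,\partial\Delta),\qquad E_\rho=\bigcup_i\{s:|s-s_i|\le\rho\}.$$
Note that $H(x)\ge d|x|$. Also, $\dist(s,\Delta)\le\ve$ if and only if $s\cdot e\le H(e)+\ve$ for all unit vectors $e$.

\begin{proposition}\label{corner}
Let $0<\rho<d$. Let $U$ be continuous on an open convex set $D\subset\R^k$, with all its upper gradients in $E_\rho$. If $U$ has a local minimum at $x_0$, then
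$$|U(x)-U(x_0)-H(x-x_0)|\le(2k+2)\rho\,|x-x_0|\quad\text{in }D.$$
\end{proposition}

\begin{proof}
Let $e$ be a unit vector. We claim that the upper slopes of $W(\tau)=U(x+\tau e)$ lie in the compact set $e\cdot E_\rho$. Indeed, let $W-\chi$ have a local maximum at $\tau_0$, which we may assume strict. As $j\to\infty$, the function $U(x+\tau e+y)-\chi(\tau)-j|y|^2$ of $\tau$ and $y\perp e$ has local maxima at points $(\tau_j,y_j)\to(\tau_0,0)$. Then $\chi'(\tau_j)\in e\cdot E_\rho$, and the claim follows. Lemma \ref{oned}, 1) now gives
$$U(x_0+\tau e)-U(x_0)\le(H(e)+\rho)\tau,\qquad\tau>0 .$$

Next, for each $i$ there are points arbitrarily close to $x_0$ where $U$ has an upper gradient within $\rho$ of $s_i$. Suppose not. Let $e$ be the inner unit normal to the facet opposite to $s_i$, so that $s_j\cdot e\le-d$ for $j\ne i$. By the argument above, applied near $x_0$, the upper slopes of $U(x_0+\tau e)$ are at most $\rho-d<0$ for small $\tau$. Since $x_0$ is a local minimum, this contradicts Lemma \ref{oned}, 1).

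Now let $e$ be any unit vector and choose $i$ with $H(e)=s_i\cdot e$. The set $e\cdot E_\rho$ is a union of $k+1$ intervals of length $2\rho$, one of them centered at $H(e)$. So there is
$$\mu\notin e\cdot E_\rho\quad\text{with}\quad H(e)-(2k+2)\rho\le\mu<H(e)-\rho .$$
At the points $x$ just found for this $i$, Lemma \ref{oned}, 2) gives $U(x+\tau e)\ge U(x)+\mu\tau$ for $\tau>0$. It remains to let $x\to x_0$.
\end{proof}

\section{Some Properties of the Special Lagrangian Operator}

We use the letter $F$ for symmetric matrices of any size. We write $X[\xi]=X\xi\cdot\xi$, and $\|\cdot\|$ is the operator norm. The derivative of $F$ at $X$ in the direction $P$ is $\Tr((I+X^2)^{-1}P)$. Hence $F$ is strictly increasing and $|F(X)-F(Y)|\le n\|X-Y\|$. If $X'$ is the restriction of the form $X$ to a subspace of codimension $k$, the interlacing of eigenvalues gives
\begin{equation}\label{inter}
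F(X)\le k\pi/2+F(X').
\end{equation}

In the next two lemmas it is essential that no bound on $X$ or $Y$ is assumed.

\begin{lemma}\label{change}
$1).$ Along a smooth path of invertible matrices $S$ one has
$$\Big|\frac{d}{d\tau}F(S^TXS)\Big|\le n\|S^{-1}\dot S\|.$$

$2).$ If $X\le Y$, $A$ is symmetric and $\|S\|,\|S^{-1}\|\le\nu$, then
$$F(S^T(Y+A)S)-F(S^T(X+A)S)\ge\frac{F(Y)-F(X)}{2\nu^2(1+\|A\|^2)} .$$
\end{lemma}

\begin{proof}
1). With $Z=S^TXS$ the derivative equals $2\Tr((I+Z^2)^{-1}ZS^{-1}\dot S)$, and $\|(I+Z^2)^{-1}Z\|\le1/2$.

2). The derivative of $Z\mapsto F(S^T(Z+A)S)$ in the direction $P$ is $\Tr(G^{-1}P)$, where
$$G=(SS^T)^{-1}+(Z+A)SS^T(Z+A)\le2\nu^2(1+\|A\|^2)(I+Z^2).$$
Take $P=Y-X\ge0$ and integrate along the segment from $X$ to $Y$.
\end{proof}

\begin{lemma}\label{gain}
Let $0<K\le1$. Suppose that, for one of the two signs,
$$X[(\xi,\alpha)]-Y[(\xi,\beta)]\le-K(\alpha\pm\beta)^2\qquad\text{for all }\xi\in\R^{n-1},\ \alpha,\beta\in\R .$$
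Then $X\le Y$ and $F(Y)-F(X)\ge2\arctan2K\ge2K$.
\end{lemma}

\begin{proof}
Taking $\alpha=\beta$ we get $X\le Y$. Reflecting the last coordinate does not change $F(Y)$, so it suffices to treat the minus sign. With $e=(0,1)$ the hypothesis reads $X[\zeta]\le Y[\zeta+\tau e]-K\tau^2$ for all $\zeta,\tau$. In particular $Y[e]\ge K$. Decreasing $K$ slightly and passing to the limit at the end, we may assume $Y[e]>K$. Minimizing in $\tau$, we get
$$X\le Y_1:=Y-\frac{Ye\otimes Ye}{Y[e]-K}\le Y .$$
The formula for the determinant of a rank one perturbation gives
$$\frac{\det(I+iY_1)}{\det(I+iY)}=\frac{w-K}{Y[e]-K},\qquad w=e^TY(I+iY)^{-1}e .$$
The number $w$ is a convex combination of numbers $\lambda/(1+i\lambda)$ with real $\lambda$, so it lies in the disc $|w+i/2|\le1/2$. Therefore $w-K$ has an argument in $[-\pi,-2\arctan2K]$. Since $F(Y)$ is an argument of $\det(I+iY)$, the nonnegative number $F(Y)-F(Y_1)$ is congruent modulo $2\pi$ to a number in $[2\arctan2K,\pi]$. Hence it is at least $2\arctan2K$.
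\end{proof}

The condition \eqref{range} enters through the following lemma.

\begin{lemma}\label{polygon}
Assume \eqref{range}. Then $m\ge2$, and there are affine functions $a,b$ on $\R^k$ such that
$$g(s):=k\pi/2+\arctan a(s)+(m-1)\arctan b(s)$$
has the following properties.

$1).$ $g=\theta$ at the vertices of $\Delta$, and $g<\theta$ at all other points of $\Delta$.

$2).$ $g((1+\gamma)s_i)>\theta$ for all $i$ and all small $\gamma>0$.

\noindent If $k\ge2$, the linear parts of $a$ and $b$ are independent.
\end{lemma}

\begin{proof}
By \eqref{range} the number $c=\theta-(k-1)\pi/2$ satisfies $|c|<(m-1)\pi/2$, so $m\ge2$. For large negative $a$ the equation $k\pi/2+\arctan a+(m-1)\arctan b=\theta$ means that
$$b=\Phi(1/a),\qquad\Phi(\tau)=\tan\frac{c+\arctan\tau}{m-1}.$$
The function $\Phi$ is smooth near $0$ and $\Phi'(0)>0$. Thus $d^2b/da^2=2\Phi'a^{-3}+\Phi''a^{-4}$ is negative on an open half-line of negative $a$. Choose $k+1$ distinct points on this strictly concave graph. Let $(a,b):\R^k\to\R^2$ be the affine map which sends $s_0,\dots,s_k$ to them.

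A convex combination of these points with at least two positive weights lies strictly below the graph, which proves 1). In particular the image of the origin lies strictly below the graph. By concavity the image of $(1+\gamma)s_i$ then lies strictly above it, which proves 2). The last claim holds since no three of the points are collinear.
\end{proof}

By 1) and compactness, for each $\rho>0$ there is $\ve\in(0,1)$ such that
\begin{equation}\label{vertex}
\dist(s,\Delta)\le\ve\ \text{ and }\ g(s)\ge\theta-\ve\quad\Longrightarrow\quad s\in E_\rho .
\end{equation}

\section{Two-Point Estimates}

We shall use \eqref{sle} in curvilinear coordinates, so we need a wider class of operators. For $\Lambda\ge1$ and $\kappa\ge0$ let $\cE(\Lambda,\kappa)$ consist of the continuous functions $\cF(z,p,X)$ such that
$$|\cF(z,p,X)-\cF(z',p',X)|\le\kappa(|z-z'|+|p-p'|)$$
and, whenever $X\le Y$,
$$\Lambda^{-1}(F(Y)-F(X))\le\cF(z,p,Y)-\cF(z,p,X)\le\Lambda\|Y-X\| .$$
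Thus $F\in\cE(n,0)$. If $v$ is a viscosity solution of $\cF(z,Dv,D^2v)=\theta$, then $-v$ solves an equation of the same class, because $F$ is odd.

In this section $v$ is a continuous solution of such an equation, $z=(y,\tau)\in\R^{n-1}\times\R$ and $e=(0,1)$. For a smooth function $\omega$ we put
$$\Psi(y,\sigma,h)=v(y,\sigma+h)-v(y,\sigma-h)-\omega(y,\sigma,h).$$

\begin{lemma}\label{two}
Let $\cF\in\cE(\Lambda,\kappa)$. Suppose that $\Psi$ has a local maximum at a point where, for one of the two signs and for all $\xi,\alpha,\beta$,
\begin{multline*}
D^2\omega\Big[\Big(\xi,\frac{\alpha+\beta}2,\frac{\alpha-\beta}2\Big)\Big]\le A[(\xi,\alpha)]-A[(\xi,\beta)]\\
-K(\alpha\pm\beta)^2+\eta(2|\xi|^2+\alpha^2+\beta^2).
\end{multline*}
Here $A$ is symmetric, $\|A\|\le1$, $0<K\le1$ and $\eta\ge0$. Then at this point
$$\frac K{2\Lambda}\le2\Lambda\eta+\kappa(2|h|+|\omega_y|+|\omega_\sigma|).$$
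\end{lemma}

\begin{proof}
Adding a quartic term to $\omega$, we make the maximum strict. For $z=(y,\tau)$ and $z'=(y',\tau')$ let
$$\Phi_j(z,z')=\omega\Big(y,\frac{\tau+\tau'}2,\frac{\tau-\tau'}2\Big)+j|y-y'|^2 .$$
As $j\to\infty$, the function $v(z)-v(z')-\Phi_j$ has local maxima at pairs $(z_j,z'_j)$ which converge to the given pair of points. Put $p_j=D_z\Phi_j$ and $p'_j=-D_{z'}\Phi_j$, so that $p_j-p'_j=(\omega_y,\omega_\sigma)$. The theorem on sums \cite[Theorem 3.2]{CIL} gives symmetric matrices $X_j,Y_j$ with
$$\cF(z_j,p_j,X_j)\ge\theta\ge\cF(z'_j,p'_j,Y_j),\qquad X_j\oplus(-Y_j)\le D^2\Phi_j+j^{-1}I .$$
We apply the last inequality to the vectors $(\xi,\alpha,\xi,\beta)$, on which the Hessian of $j|y-y'|^2$ vanishes. It shows that $X_j-\eta_jI-A$ and $Y_j+\eta_jI-A$ satisfy the hypothesis of Lemma \ref{gain} for some positive $\eta_j\to\eta$. By that lemma and Lemma \ref{change}, 2),
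$$X_j-\eta_jI\le Y_j+\eta_jI,\qquad F(Y_j+\eta_jI)-F(X_j-\eta_jI)\ge K/2 .$$
Therefore
\begin{align*}
\frac K{2\Lambda}&\le\cF(z_j,p_j,Y_j+\eta_jI)-\cF(z_j,p_j,X_j-\eta_jI)\\
&\le2\Lambda\eta_j+\kappa(|z_j-z'_j|+|p_j-p'_j|),
\end{align*}
and we let $j\to\infty$.
\end{proof}

The next statement is our main analytic tool. Its first part is a one-sided version, in any dimension, of the small oscillation estimate of \cite{LW}.

\begin{proposition}\label{est}
For $\Lambda\ge1$ and $0<\ve\le1/2$ there is $\delta=\delta(\Lambda,\ve)>0$ with the following property. Let $v$ solve an equation of class $\cE(\Lambda,\delta)$ in $B_R$, $R\ge7$. Suppose that $v(z+he)-v(z)\le\delta$ whenever $h\ge0$ and $z,z+he\in B_R$.

$1).$ One has $v(z+he)-v(z)\le\ve h$ whenever $h\ge0$ and $z,z+he\in B_{R-2}$.

$2).$ If $v$ is even in $\tau$, then $v(y,\tau)-v(y,0)\le\ve\tau^2$ in $B_2$.
\end{proposition}

\begin{proof}
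1). Fix $z_0\in B_{R-2}$. On the set $|(y,\sigma)-z_0|\le1$, $0\le h\le1$ take
$$\omega=\ve(2h-h^2)+\delta|(y,\sigma)-z_0|^2 .$$
If $\delta\le\ve$, then $\Psi\le0$ on the boundary of this set. At an interior maximum Lemma \ref{two} applies with the minus sign, $A=0$, $K=\ve/2$ and $\eta=\delta$. It gives $\ve/4\Lambda\le2\Lambda\delta+\delta(2+4\delta)$, which is false for small $\delta$. So $\Psi\le0$, and $v(z_0+he)-v(z_0-he)\le2\ve h$ for $0\le h\le1$. Longer segments are handled by subdivision.

2). Put $\ve'=\ve/16\Lambda^2$. Take $\delta$ so small that 1) holds with $\ve'/2$ in place of $\ve$. Fix $|y_0|<2$. On the set $|y-y_0|\le1$, $0\le\sigma,h\le1$ take
$$\omega=h\chi(y,\sigma),\qquad\chi=\ve(2\sigma-\sigma^2)+\ve'|y-y_0|^2 .$$
Since $v$ is even,
$$v(y,\sigma+h)-v(y,\sigma-h)=v(y,\sigma+h)-v(y,|\sigma-h|)\le\ve'\min(\sigma,h).$$
Also $\omega\ge\ve\sigma h+\ve'h|y-y_0|^2$. Hence $\Psi\le0$ on the boundary of the set. The quadratic form in Lemma \ref{two} now equals
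$$\frac12\chi_\sigma(\alpha^2-\beta^2)+(\alpha-\beta)\chi_y\cdot\xi-\frac{\ve h}2(\alpha+\beta)^2+2\ve'h|\xi|^2 .$$
So at an interior maximum the lemma applies with the plus sign and
$$A[(\xi,\alpha)]=\tfrac12\chi_\sigma\alpha^2+\alpha\chi_y\cdot\xi,\qquad K=\ve h/2,\qquad\eta=\ve'h;$$
note that $\|A\|\le\ve+\ve'\le1$. Since $|\omega_y|+|\omega_\sigma|\le2h$, we get $\ve h/4\Lambda\le\ve h/8\Lambda+4\delta h$. This is false for $\delta<\ve/32\Lambda$. Thus $\Psi\le0$, and we put $y=y_0$, $\sigma=h=|\tau|/2$.
\end{proof}

\section{Construction of Corners}

We are ready to prove the main theorem.

\begin{theorem}\label{main}
Let $n\ge3$, $k\ge1$ and $|\theta|<n\pi/2$. The following are equivalent:

\smallskip
$(a)$ $(2k-n)\pi/2<\theta<(n-2)\pi/2$;

$(b)$ some solution of \eqref{sle} in a domain of $\R^n$ has a $k$-corner;

$(c)$ for some polynomial $f$ the solution of \eqref{dp} has a $k$-corner in $B$.

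\smallskip\noindent
Moreover, let $(a)$ hold and let $\Delta$ and $\ve_0\in(0,d)$ be given. Then $f$ can be chosen so that near some point $(x_0,0)\in B$, for some $M,C>0$,
\begin{equation}\label{shape}
|u(x,t)-u(x_0,0)-MH(x-x_0)|\le\ve_0M|x-x_0|+C|t|^2 .
\end{equation}
\end{theorem}

\begin{proof}
Clearly $(c)$ implies $(b)$. By Proposition \ref{nec} and the analyticity of solutions for $\theta\ge(n-2)\pi/2$ \cite{WY2}, $(b)$ implies $(a)$. If \eqref{shape} holds, then $\partial u(x_0,0)$ lies in $\R^k\times\{0\}$ and contains a $k$-dimensional ball of radius $M(d-\ve_0)$. So it remains to deduce \eqref{shape} from $(a)$. We work in $B_{10}$; the scaling $u(10z)/100$ returns us to $B$.

Take $a,b,g$ from Lemma \ref{polygon}, put $\rho=\ve_0/(2k+2)$, and take $\ve$ from \eqref{vertex}. Consider the $m\times m$ matrix $A(s)=\diag(a(s),b(s),\dots,b(s))$, so that $g(s)=k\pi/2+F(A(s))$. Write
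$$\tfrac12A(s)[t]=P(t)+s\cdot Q(t).$$
Here $P$ and $Q=(Q_1,\dots,Q_k)$ are quadratic and even in each $t_j$. We shall choose first a small $\gamma>0$ and then a large $N$. Put
$$T(x,t)=(x+N^{-2}Q(t),\,t),\qquad V(x,t)=N^2H(x)+\frac N2|x|^2,\qquad\psi=V\circ T+P .$$
Let $f$ be a polynomial, even in each $t_j$, with $|f-\psi|\le\gamma$ on $\partial B_{10}$. Let $u$ be the solution with these data, and define $v$ by $u=v\circ T+P$. By uniqueness $u$ is even in each $t_j$, and hence so is $v$. By the chain rule $v$ solves $\cF(z,Dv,D^2v)=\theta$, where
$$\cF(z,p,X)=F\big(S^T\big(X+0\oplus A(N^{-2}p_x)\big)S\big),\qquad S=DT .$$
The matrix $S$ depends only on $t$, and $S-I=O(N^{-2})$ in $C^1$ for $|t|\le10$. By Lemma \ref{change}, 1), replacing $S$ by $I$ changes $\cF$ by $O(N^{-2})$, uniformly in $p$ and $X$.

\smallskip
{\em Step 1. Barriers.} The function $V+\gamma|t|^2$ is the maximum of $k+1$ quadratic polynomials. As $N\to\infty$, the value of $\cF$ on the $i$-th of them tends, uniformly on $T(B_{10})$, to
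$$k\pi/2+F(A(s_i)+2\gamma I)>g(s_i)=\theta .$$
So $V+\gamma|t|^2$ is a subsolution for large $N$. If $\phi$ touches $V-\gamma|t|^2$ from below, then $\phi_x\in N^2\Delta+Nx$ and $D^2_t\phi\le-2\gamma I$ at the point of contact. By \eqref{inter} the value of $\cF$ on $\phi$ is at most
$$k\pi/2+\max_{s\in\Delta}F(A(s)-2\gamma I)+O(N^{-1}).$$
This is less than $\theta$ for large $N$, so $V-\gamma|t|^2$ is a supersolution. Thus $\psi+\gamma|t|^2-101\gamma$ and $\psi-\gamma|t|^2+101\gamma$ are barriers for $u$, and
\begin{equation}\label{close}
|u-\psi|\le101\gamma\ \text{ in }B_{10},\qquad|v-V|\le101\gamma\ \text{ in }T(B_{10}).
\end{equation}

{\em Step 2. The gradient stays near the simplex.} Let $e\in\R^k\times\{0\}$ be a unit vector. In $B_{10}$ we have $\psi(z+he)-\psi(z)\le(N^2H(e)+11N)h$ for $h\ge0$. We require $202\gamma\le\delta(n,1/2)$ and apply Proposition \ref{est}, 1) to the solution $u-(N^2H(e)+11N)\,e\cdot z$ of \eqref{sle}. This gives
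\begin{equation}\label{lip}
u(z+he)-u(z)\le(N^2H(e)+12N)h\quad\text{in }B_8 .
\end{equation}
Since $T(z+he)=T(z)+he$, the same holds for $v$ in $B_7\subset T(B_8)$. Hence any $\phi$ touching $v$ in $B_7$, from above or from below, satisfies
\begin{equation}\label{near}
\dist(N^{-2}\phi_x,\Delta)\le12/N\le\ve
\end{equation}
at the point of contact.

\smallskip
{\em Step 3. A second order bound in $t$.} Let $\Pi$ be the nearest point projection onto $\{s:\dist(s,\Delta)\le1\}$. By \eqref{near}, $v$ remains a solution in $B_7$ if we replace $A$ by $A\circ\Pi$ in $\cF$. By Lemma \ref{change} the new operator belongs to $\cE(\Lambda,CN^{-2})$, where $\Lambda$ and $C$ do not depend on $\gamma$ or on the large number $N$. We require
$$202\gamma\le\delta(\Lambda,\ve/2m),\qquad CN^{-2}\le\delta(\Lambda,\ve/2m).$$
As $V$ does not depend on $t$, \eqref{close} allows us to apply Proposition \ref{est}, 2) to $v$ and to $-v$ in each variable $t_j$. Adding the results, we get
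\begin{equation}\label{second}
|v(x,t)-v(x,0)|\le\frac{\ve}{2m}|t|^2\quad\text{in }B_2 .
\end{equation}

{\em Step 4. The gradient stays near the vertices.} Let $U(x)=N^{-2}v(x,0)=N^{-2}u(x,0)$ for $|x|\le1$. Suppose that $\chi$ touches $U$ from above at an interior point $x$, with gradient $s$. By \eqref{second} the function $N^2\chi+\ve|t|^2/2m$ touches $v$ from above at $(x,0)$, where $S=I$. Therefore
$$\theta\le F(N^2D^2\chi)+F\Big(A(s)+\frac\ve mI\Big)\le g(s)+\ve .$$
Together with \eqref{near} and \eqref{vertex} this gives $s\in E_\rho$.

By \eqref{close}, $U$ is uniformly close to $H$ for large $N$, so it has a minimum at a point $x_0$ with $|x_0|<1$. Proposition \ref{corner} gives \eqref{shape} for $t=0$, with $M=N^2$. Finally, \eqref{second} and the bound \eqref{lip} for $v$ show that $|u(x,t)-u(x,0)|\le C|t|^2$ near $(x_0,0)$.
\end{proof}

With rotational symmetry we get corners along a whole orbit.

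\begin{theorem}\label{torus}
Let $k\ge2$ and let \eqref{range} hold. Then there are a product of round spheres $\Sigma=S^1\times S^{n-k-1}\subset\R^n$ and a solution of \eqref{sle} near $\Sigma$ which has a $k$-corner at every point of $\Sigma$.
\end{theorem}

\begin{proof}
Take $\Delta,a,b,g$ as in Lemma \ref{polygon}. After a linear change of the variable $s=(s^1,\dots,s^k)$ we have $a=a_0+s^1$ and $b=b_0+s^2$. Fix $\rho<d/(2k+2)$ and take $\ve$ from \eqref{vertex}. Fix $\gamma\in(0,1)$ as in Lemma \ref{polygon}, 2), so small that $(1+\gamma)\Delta$ lies within $\ve/2$ of $\Delta$.

For $z=(\xi,\zeta,y)\in\R^2\times\R^m\times\R^{k-2}$ put $x(z)=(|\xi|-1,|\zeta|-1,y)\in\R^k$. The {\em lift} of a function $U(x)$ is $a_0x_1+b_0x_2+U(x)$, regarded as a function of $z$. For smooth $U$ the value of $F$ on the Hessian of the lift is $\cF(x,DU,D^2U)$, where
$$\cF(x,s,X)=F(X)+\arctan\frac{a(s)}{1+x_1}+(m-1)\arctan\frac{b(s)}{1+x_2}.$$
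For $|x|\le1/2$ this operator is of class $\cE(k,C)$ with $C=C(n)$, and
\begin{equation}\label{red}
\cF(x,s,X)\le g(s)+C|x| .
\end{equation}
For a small $r>0$ let $D=\{H<r\}\subset B_{r/d}$ and
$$U^\pm=(1\mp\gamma)(H-r)+\frac{|x|^2}{2\sqrt r}.$$

The function $U^-$ is the maximum of $k+1$ quadratic polynomials. On them $\cF$ tends to $g((1+\gamma)s_i)>\theta$ as $r\to0$, uniformly in $D$. So the lift of $U^-$ is a subsolution.

Let $\phi$ touch the lift of $U^+$ from below. Its derivatives in the coordinates $x$ form the vector $(a_0,b_0,0)+s$ with $\dist(s,(1-\gamma)\Delta)\le\sqrt r/d$. On the orbit $x=\mathrm{const}$ the function $\phi$ has a local maximum. So on the tangent space of the orbit
$$D^2\phi\le\diag\Big(\frac{a(s)}{1+x_1},\frac{b(s)}{1+x_2},\dots,\frac{b(s)}{1+x_2}\Big).$$
By \eqref{inter} and Lemma \ref{polygon}, 1), $F(D^2\phi)\le g(s)+O(r)<\theta$ for small $r$. Thus the lift of $U^+$ is a supersolution.

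Since $U^-=U^+$ on $\partial D$, there is a unique solution between the two lifts. By uniqueness it is invariant under $O(2)\times O(m)$. So it is the lift of a function $U$, which solves $\cF=\theta$ in $D$ and satisfies $U^-\le U\le U^+$.

Let $e\in\R^k$ be a unit vector and $L=(1+\gamma)H(e)+\sqrt r/d$. The slopes of $U^\pm$ in the direction $e$ are at most $L$. For $h\ge0$ and $x\pm he\in\overline D$, which forces $h\le r/d$, consider
$$U(x+he)-U(x-he)-2Lh-h(r/d-h).$$
This is zero if $h=0$. It is nonpositive if $x+he\in\partial D$, by comparison with $U^-$, and if $x-he\in\partial D$, by comparison with $U^+$. At an interior maximum Lemma \ref{two}, with $K=1/2$, $A=0$ and $\eta=0$, would give $1/4k\le2Cr/d$. So the expression is nonpositive everywhere when $r$ is small.

Hence, for small $r$, every upper gradient $s$ of $U$ satisfies $\dist(s,\Delta)\le\ve$. By \eqref{red} it also satisfies $g(s)\ge\theta-\ve$, and so $s\in E_\rho$. Since $U(0)<0\le U|_{\partial D}$, the function $U$ has a minimum at some $x_0\in D$. By Proposition \ref{corner} it has a $k$-corner there. As $z\mapsto x(z)$ is a submersion, we can take $\Sigma=\{z:x(z)=x_0\}$.
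\end{proof}

In dimension three the data can be written down. Here the estimates of Section 4 are replaced by Alexandrov's reflection method \cite{A}, with planes turning about a distant axis.

\begin{theorem}\label{quartic}
Let $n=3$, $|\theta|<\pi/2$ and $z=(x,t_1,t_2)$. If $M\ge M_0(\theta)$ and $N\ge N_0(\theta,M)$, then the solution of \eqref{dp} with
$$f=\frac M2\Big(N^2x+\frac{t_1^2-t_2^2}2\Big)^2+\frac N2x^2$$
is not differentiable at some point of the $x$-axis in $B$.
\end{theorem}

\begin{proof}
Define $a>0$ by $\theta=\pi/2-2\arctan a$, and let $J=\diag(1,-1)$. Choose $\sigma_0>0$ so large that
\begin{equation}\label{q1}
F\big(\sigma J-(a+2+|\sigma|/2)I\big)\ge-\arctan a\quad\text{for }|\sigma|\ge\sigma_0 ;
\end{equation}
this is possible since the left side tends to $0$ as $|\sigma|\to\infty$. The function $F(\sigma J-aI)$ is minimal at $\sigma=0$, where it equals $\theta-\pi/2$. By the strict monotonicity of $F$ and compactness there is $\ve\in(0,1/4)$ such that
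\begin{equation}\label{q2}
\frac\pi2+F\big(\sigma J-(a+3\ve)I+2t\otimes t\big)\ge\theta+\ve\quad\text{for }|\sigma|\le\sigma_0,\ \frac12\le|t|\le1 .
\end{equation}
Let $M\ge M_0:=\sigma_0^2/2\ve$, and let $N$ be large.

\smallskip
{\em Step 1. A lower barrier.} Put
$$\ell=N^2x+\frac{t_1^2-t_2^2}2,\qquad\lambda=\frac{1-|z|^2}2,\qquad q_\sigma=\sigma\ell-\frac{\sigma^2}{2M}+\frac N2x^2 .$$
Let $\psi$ be the maximum on $\overline B$ of the two families
\begin{align*}
&q_\sigma+(a+\ve)\lambda+\lambda^2,&&|\sigma|\le\sigma_0,\\
&q_\sigma+(a+2+N^{-2}|\sigma|)\lambda,&&\sigma_0\le|\sigma|\le2MN^2 .
\end{align*}
Then $\psi=\max_\sigma q_\sigma=f$ on $\partial B$. By \eqref{q1}, on the Hessian of a member of the second family
$$F\ge\arctan(N-a-2-2M)-\arctan a>\theta .$$
Suppose that a member of the first family attains the maximum at $z$. Compare it with the members of the second family with $|\sigma|=j\sigma_0$ and $\sigma\ell\ge0$, for $j=1,2$. We get
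$$(j-1)\sigma_0|\ell|+\lambda\le j^2\sigma_0^2/2M .$$
Thus $\lambda\le\ve$ and $|\ell|\le2\sigma_0/M$, whence $x=O(N^{-2})$ and $|t|\ge1/2$. The Hessian of this member at $z$ is
$$N\oplus\sigma J-(a+\ve+2\lambda)I+2z\otimes z .$$
By \eqref{q2} the value of $F$ on it is at least $\theta+\ve-O(N^{-1})>\theta$. So $\psi$ is a subsolution and $\psi\le u$.

\smallskip
{\em Step 2. Reflections.} Put $p=a+\ve/2$, $w=u-p\lambda$ and $w_0=\psi-p\lambda$. Then $w\ge w_0$, with equality on $\partial B$. The function $w$ solves $F(D^2w-pI)=\theta$, an equation invariant under all isometries. The fields
$$Z_1=(1+N^{-2}x)\partial_{t_1}-N^{-2}t_1\partial_x,\qquad Z_2=(1-N^{-2}x)\partial_{t_2}+N^{-2}t_2\partial_x$$
generate the rotations about the lines $\{x=-N^2,\ t_1=0\}$ and $\{x=N^2,\ t_2=0\}$. We have $Z_j\lambda=-t_j$ and $Z_j\ell=N^{-2}xt_j$. Hence
$$Z_jq_\sigma\le(N^{-2}|\sigma|+N^{-1})t_j\quad\text{for }t_j\ge0 .$$
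It follows that each member of the two families, minus $p\lambda$, is nonincreasing along $Z_j$ in $\overline B\cap\{t_j\ge0\}$. The same is then true of $w_0$.

Let $\vartheta$ be the angle about the first line, with $\vartheta=0$ on $B\cap\{t_1=0\}$. On each orbit $|z|$ increases with $|\vartheta|$, while $w_0$ is even in $\vartheta$ and does not increase with $|\vartheta|$. For $\mu>0$ let $R$ be the reflection $\vartheta\mapsto2\mu-\vartheta$. On $\Omega=B\cap\{\vartheta>\mu\}$ it decreases $|\vartheta|$, so it maps $\Omega$ into $B$. On the flat part of $\partial\Omega$ we have $w=w\circ R$, and on the spherical part
$$w=w_0\le w_0\circ R\le w\circ R .$$
Therefore $w\le w\circ R$ in $\Omega$. Taking $\mu=\vartheta/2$, and arguing symmetrically for $\vartheta<0$, we see that on each orbit $w$ is largest at $t_1=0$. The same holds for the second rotation. With $W(x)=w(x,0,0)$ we obtain $w(z)\le W(X(z))$, where $X$ is smooth and
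$$X(z)=x+\frac{t_1^2}{2(N^2+x)}-\frac{t_2^2}{2(N^2-x)}+O(|t|^4).$$

{\em Step 3. A gap in the slopes.} Let $\chi$ touch $W$ from above at $x\in(-1,1)$. Then $\chi(X(z))+p\lambda$ touches $u$ from above at $(x,0,0)$, with Hessian
$$\diag\Big(\chi''-p,\ \frac{\chi'}{N^2+x}-p,\ -\frac{\chi'}{N^2-x}-p\Big).$$
Hence $\theta\le\pi/2-2\arctan p+2|\chi'|/(N^2-1)$. This means that
$$|\chi'|\ge c:=(N^2-1)(\arctan p-\arctan a)>0 .$$
The polynomial $(MN^4+N/2)x^2+M/4+a\lambda$ is a supersolution which is at least $f$ on $\partial B$. So $W(0)\le M/4<W(\pm1)$, and $W$ has an interior minimum $x_0$.

By Lemma \ref{oned}, 1) there are points arbitrarily close to $x_0$ where $W$ has an upper slope $\ge-c/2$, and therefore $\ge c$. By Lemma \ref{oned}, 2), $W(x)\ge W(x_0)+c(x-x_0)/2$ for $x>x_0$. The same argument applies to $W(-x)$. Thus $W(x)\ge W(x_0)+c|x-x_0|/2$, and $u$ is not differentiable at $(x_0,0,0)$.
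\end{proof}

\begin{remark}
If $f$ is quadratic, the solution of \eqref{dp} is $f+c(|z|^2-1)$ for a suitable constant $c$. So in $\R^3$ the least degree of data with a singular solution is three or four. We do not know which.
\end{remark}

\begin{remark}
Passing from $u$ to $-u$, we see that superdifferentials of dimension $k\ge1$ occur exactly when $-(n-2)\pi/2<\theta<(n-2k)\pi/2$. We do not prove that our examples are semi-convex, so we make no claim about the semi-convexity constants discussed in \cite{MSh}.
\end{remark}

\end{document}
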